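\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\D{\mathbb D}
\def\A{\mathcal A}
\def\PP{\mathcal P}
\def\Re{\operatorname{Re}}

\title{Products of quasiconformal Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a weight in the plane belongs to the Muckenhoupt class $A_\infty$ if and only if it is comparable to the geometric mean of finitely many quasiconformal Jacobians. When the logarithm of the weight is small in $BMO$, a product of five Jacobians is enough. These are converses to classical theorems of Gehring and Reimann.
\end{abstract}

\section{Introduction}

This paper is concerned with the weights $w$ in the plane for which
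\begin{equation}\label{mean}
C^{-1}w\leq \big(J_{f_1}J_{f_2}\cdots J_{f_m}\big)^{1/m}\leq C\,w\qquad\text{a.e. in }\C,
\end{equation}
for some quasiconformal mappings $f_j:\C\to\C$. Here $J_f=|\partial f|^2-|\bar\partial f|^2$, and a $W^{1,2}_{loc}$ homeomorphism $f$ is $K$-quasiconformal if $\bar\partial f=\mu\,\partial f$ with $\|\mu\|_\infty\le\frac{K-1}{K+1}$. Gehring \cite{Ge} proved that $J_f\in A_\infty$, and Reimann \cite{Re} that $\log J_f\in BMO$.

The case $m=1$ of \eqref{mean} is the quasiconformal Jacobian problem of David and Semmes \cite{DS}. There the condition $w\in A_\infty$ is far from sufficient. For instance, if $J_f$ were comparable to $|x_2|^\epsilon$ with $\epsilon>0$, then $f$ would be constant on the real axis. The strong $A_\infty$ condition of \cite{DS} excludes this example, but is not sufficient either, as shown by Semmes \cite{Se} in higher dimensions and by Laakso \cite{La} in the plane. Bishop \cite{Bi} even found a counterexample in $A_1$. Recently, Kovalev \cite{Ko} has shown that there are null sets on which no quasiconformal Jacobian blows up. The positive results concern special weights, such as exponentials of logarithmic potentials or of critical Sobolev functions \cite{BL,BHS1,BHS2}, and weights that are singular on a set of dimension less than one \cite{KM}.

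We solve the multiplicative form of the problem, in which $m$ is free. None of the above obstructions survives.

\begin{thm}\label{main}
A weight $w$ on $\C$ satisfies \eqref{mean} for some $m$ and some quasiconformal mappings $f_1,\dots,f_m$ if and only if $w\in A_\infty$. If $w\in A_p$, $1<p<\infty$, then $m$, $C$ and the distortion of the $f_j$ can be bounded in terms of $p$ and $[w]_{A_p}$.
\end{thm}

In particular, this applies to the weights of Laakso and Bishop. It also shows that any necessary condition for the case $m=1$ that is stable under comparability and geometric means is already implied by $A_\infty$. The case $m=1$ itself is not settled here.

The main tool is the following result, in which the number of mappings is fixed. We write $\|\cdot\|_*$ for the $BMO$ seminorm.

\begin{thm}\label{five}
There are absolute constants $\epsilon_0,C>0$ with the following property. If $u$ is real valued and $\|u\|_*\le\epsilon\le\epsilon_0$, then there are $(1+C\sqrt\epsilon)$-quasiconformal mappings $f_1,\dots,f_5$ of $\C$ such that
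$$C^{-1}e^u\le J_{f_1}J_{f_2}J_{f_3}J_{f_4}J_{f_5}\le C\,e^u\qquad\text{a.e.}$$
\end{thm}

The order $\sqrt\epsilon$ is optimal (Proposition \ref{sharp}). Applying Theorem \ref{five} to a small multiple of $u$, one gets a converse to Reimann's theorem. To our knowledge, it was not known that the functions $\log J_f$ span $BMO$ modulo $L^\infty$.

\begin{coro}
Let $K>1$. A real function $u$ belongs to $BMO(\C)$ if and only if
$$u=c\,(\log J_{f_1}+\dots+\log J_{f_5})+g,$$
where $c>0$, $g\in L^\infty$ and the $f_j$ are $K$-quasiconformal.
\end{coro}

Theorem \ref{five} cannot be proved by linearization. To first order, $\log J_f$ is $2\Re S\mu$, where $S$ is the Beurling transform, and such a function cannot behave like $\log|x_2|$. We choose five Beltrami coefficients with sum zero, and use the second order term instead. The coefficients are built from unimodular functions $e^{i\alpha}$ with $\alpha\in BMO$, which turns this term into a double commutator acting on $\alpha$. The commutator is approximately onto $BMO$, and Brouwer's theorem removes the error. Theorem \ref{main} then follows by a duality argument, based on the change of variables $w\mapsto (w\circ f)J_f$ and on an order property of the cone $BLO$.

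Several ingredients are borrowed. The holomorphic dependence of $\log\partial f\in BMO$ on $\mu$ was studied by Hamilton \cite{Ha}. Conjugation by $e^{\lambda\alpha}$ is the device of Coifman, Rochberg and Weiss \cite{CRW}, and functions of constant modulus are used to keep a $BMO$ construction bounded in Uchiyama's work \cite{U2}. We also use Carleson's representation of $BMO$ functions \cite{Ca}, and Nash's idea \cite{Na} of producing a slowly varying term from products of fast oscillations.

Section \ref{bil} deals with the second order term. Theorems \ref{five} and \ref{main} are proved in Sections \ref{prod} and \ref{geom}, and Section \ref{app} contains some applications. Throughout, $Q$ is a square with sides parallel to the axes, $x_Q$ and $\ell(Q)$ are its center and sidelength, and $u_Q=\fint_Qu$. The letter $M$ stands for the Hardy--Littlewood maximal operator, and the value of $C$ may vary from line to line. For standard facts on quasiconformal mappings and weights, see \cite{AIM} and \cite{GR}.

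\section{A double commutator}\label{bil}

In this section all constants are absolute. Periodic functions are functions on $\T^2=\C/2\pi\mathbb Z^2$, and their $BMO$ seminorm is computed in $\C$. Let $e_\xi(x)=e^{i\xi\cdot x}$. The periodic Beurling transform is given by $Se_\xi=\sigma(\xi)e_\xi$, where $\sigma(\xi)=\bar\xi/\xi$ and $\sigma(0)=0$. It is bounded on periodic $BMO$. We define the symmetric bilinear operators
$$B(\mu,\nu)=S(\mu\,S\nu+\nu\,S\mu)-S\mu\,S\nu,\qquad N(\mu,\nu)=S^2(\mu\nu)-B(\mu,\nu).$$
Thus
\begin{equation}\label{symbol}
N(e_\xi,e_\eta)=\big(\sigma(\xi+\eta)-\sigma(\xi)\big)\big(\sigma(\xi+\eta)-\sigma(\eta)\big)\,e_{\xi+\eta}.
\end{equation}
The first lemma relates the action of $N$ on $BMO$ to the action of $B$ on bounded functions.

\begin{lemma}\label{conj}
There is $c_0>0$ such that, for every smooth periodic $\alpha$ with $\|\alpha\|_*\le c_0$,
$$\|B(e^{i\alpha},e^{-i\alpha})+N(\alpha,\alpha)\|_*\le C\|\alpha\|_*^4.$$
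\end{lemma}

\begin{proof}
Put $\|\mu\|_Y^8=\int_\C|\mu|^8(1+|x|)^{-3}dx$. We claim that
\begin{equation}\label{osc}
\inf_{c\in\C}\int_\D|B(\mu,\nu)-c|\le C\|\mu\|_Y\|\nu\|_Y.
\end{equation}
Assume first that $\mu,\nu$ are Schwartz functions, and that $S$ is the Beurling transform of the plane, with kernel $-1/(\pi z^2)$. Let $k_z(x)=1/(z-x)$. The identity
$$\frac1{(z-x)^2(x-y)^2}+\frac1{(z-y)^2(x-y)^2}-\frac1{(z-x)^2(z-y)^2}=\frac{2\,k_z(x)k_z(y)}{(x-y)^2},$$
integrated against $\mu(x)\nu(y)$ over $|x-y|>\delta$, gives as $\delta\to0$
\begin{equation}\label{kernel}
B(\mu,\nu)(z)=-\frac2\pi\int_\C\mu k_z\,S(\nu k_z),
\end{equation}
provided that $\mu$ and $\nu$ vanish near $z$. It is enough that $\nu$ vanishes near $z$. Indeed, multiply $\mu$ by a radial cutoff that removes a shrinking disc centered at $z$. The left hand side converges by the definition of the principal value and the $L^2$ bound for $S$. The right hand side converges because $\mu k_z\in L^{4/3}$ and $\nu k_z\in L^4$.

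Use a smooth cutoff to write $\mu=\mu_0+\mu_1$, with $\mu_0$ supported in $3\D$ and $\mu_1=0$ on $2\D$, and do the same for $\nu$. Then $\|B(\mu_0,\nu_0)\|_2\le C\|\mu_0\|_4\|\nu_0\|_4$. For $z\in\D$, H\"older's inequality gives
$$\|\mu_0k_z\|_{4/3}+\|\mu_1k_z\|_4+\|\mu_1(k_z-k_0)\|_{4/3}\le C\|\mu\|_Y,$$
and similarly for $\nu$. By \eqref{kernel} and the boundedness of $S$ on $L^4$ and $L^{4/3}$, the functions $B(\mu_0,\nu_1)$, $B(\mu_1,\nu_0)$ and $B(\mu_1,\nu_1)-B(\mu_1,\nu_1)(0)$ are bounded on $\D$ by $C\|\mu\|_Y\|\nu\|_Y$. This proves \eqref{osc} for Schwartz functions.

Next, let $\chi_R(x)=e^{-|x/R|^2}$. Writing $B$ as a bilinear Fourier multiplier, one sees that $|B(\chi_Re_\xi,\chi_Re_\eta)|\le3$. As $R\to\infty$, this function converges pointwise to the periodic $B(e_\xi,e_\eta)$ if $\xi+\eta\ne0$, and to a constant otherwise. (If $\xi=0\neq\eta$, the symbol tends to $\sigma(\eta)^2$ from every direction.) Summing the Fourier series, we get \eqref{osc} for smooth functions that are periodic with respect to any dilate of the lattice.

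Now let $D$ be a disc. The function $F(\lambda)=B(e^{\lambda\alpha},e^{-\lambda\alpha})$ does not change if we subtract from $\alpha$ its mean over $D$. After doing so, and rescaling $D$ to $\D$, the John--Nirenberg inequality gives $\|e^{\pm\lambda\alpha}\|_Y\le C$ whenever $|\lambda|\|\alpha\|_*\le2c_0$, if $c_0$ is small. Hence $\|F(\lambda)\|_*\le C$ for these $\lambda\in\C$. But $F$ is entire and even, $F(0)=0$, and the coefficient of $\lambda^2$ is $B(1,\alpha^2)-B(\alpha,\alpha)=N(\alpha,\alpha)$. The lemma follows from Cauchy's estimates, on setting $\lambda=i$.
\end{proof}

We will need two familiar estimates for lacunary sums. Given an integer $L\ge100$ and a finite sequence of functions $F_n$, let
$$[F_n]=\sup_n\|F_n\|_\infty+\sup_Q\sum_{n:\,L^{-n}\le\ell(Q)}\fint_Q|F_n|.$$

\begin{lemma}\label{sums}
Let the $F_n$ be trigonometric polynomials. The following hold with $C$ independent of $L$.
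\begin{enumerate}
\item[(a)] If $F_n$ has spectrum in $\{|\xi|\le4L^n\}$, then $\|\sum F_n\|_*\le C[F_n]$.
\item[(b)] If $F_n$ has spectrum in $\{L^n/2\le|\xi|\le2L^n\}$, then $\|\sum F_n\|_*^2\le C[\,|F_n|^2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Q$. By Bernstein's inequality, the terms with $L^{-n}>\ell(Q)$ have total oscillation at most $C\sup\|F_n\|_\infty$ on $Q$. This gives (a). For (b), take a Schwartz function $\chi$ adapted to $Q$, with $|\chi|\ge1$ on $Q$ and spectrum in $\{|\xi|\le1/(4\ell(Q))\}$. The functions $\chi F_n$ with $L^{-n}\le\ell(Q)$ are orthogonal in $L^2(\C)$. Tiling $\C$ by translates of $Q$, we get $\sum\int|\chi F_n|^2\le C|Q|\,[\,|F_n|^2]$, the sum being over these $n$.
\end{proof}

Fix a real radial Schwartz function $\psi$ with $\hat\psi=1$ for $|\xi|\le1/2$ and $\hat\psi=0$ for $|\xi|\ge1$. Write $\psi_t=t^{-2}\psi(\cdot/t)$. For $P\ge1$ and periodic $u$, let $\Pi_Pu=\psi_{1/P}*u-\fint_{\T^2}u$, so that $\|\Pi_Pu\|_*\le\|\psi\|_1\|u\|_*$. Let $X_P$ be the set of real trigonometric polynomials $b$ with mean zero, spectrum in $\{|\xi|\le P\}$, and $\|b\|_*\le1$. It is compact, convex and finite dimensional.

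\begin{prop}\label{onto}
There is an absolute constant $A$ with the following property. For every $P$ there are continuous maps $b\mapsto U$, $b\mapsto V$, from $X_P$ into a finite dimensional space of real trigonometric polynomials, such that
$$\|U\|_*+\|V\|_*\le A,\qquad\|\Pi_P(N(U,V)-b)\|_*\le\tfrac14.$$
\end{prop}

\begin{proof}
\emph{Step 1: representation of $b$.} The duality and maximal theorems of Fefferman and Stein \cite{FS}, in their periodic form (see also \cite{Go}), give
$$\int_{\T^2}bh\le C_1\int_{\T^2}\sup_{0<t\le1}|\psi_t*h|$$
for real $h\in L^2(\T^2)$ and real $b$ with mean zero and $\|b\|_*\le1$. The right hand side is the support function of the convex set of finite sums $\sum_t\psi_t*g_t$, where $0<t\le1$, the $g_t$ are real and periodic, and $\sum_t|g_t|\le C_1$ pointwise. By the Hahn--Banach theorem, $X_P$ lies in the $L^2$ closure of this set. Using a finite partition of unity on $X_P$, we obtain a finite set of values of $t$, and functions $g_t\in L^\infty(\T^2)$ depending continuously on $b$, with
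\begin{equation}\label{bal}
\sum_t|g_t|\le C_1,\qquad\Big\|\Pi_P\Big(\sum_t\psi_t*g_t-b\Big)\Big\|_*\le\tfrac18.
\end{equation}

\emph{Step 2: the amplitudes.} Let $L\geq100$ be an integer, to be fixed at the end. The constants $C$ below do not depend on it. Put $R=L^6$, $I_j=(R^{-j},R^{1-j}]$ for $j\ge1$, and $\Phi(x)=(1+|x|^2)^{-2}$. Define
$$d_j=\sum_{t\in I_j}\psi_t*g_t,\qquad\rho_j=\sum_{t\in I_j}\Phi_t*|g_t|.$$
Then $d_j$ has spectrum in $\{|\xi|\le R^j\}$, and
\begin{equation}\label{slow}
\begin{gathered}
|d_j|+R^{-j}|\nabla d_j|+R^{-j}|\nabla\rho_j|\le C\rho_j,\\
\rho_j(x+y)\le C(1+R^j|y|)^4\rho_j(x).
\end{gathered}
\end{equation}
Let $a_j$ and $a_j'$ be the convolutions of $\rho_j^{1/2}$ and $d_j\rho_j^{-1/2}$ with $\psi_{L^{-6j-1}}$. Both are taken to be $0$ if $\rho_j\equiv0$. They are real, have spectrum in $\{|\xi|\le L^{6j+1}\}$, and depend continuously on $b$, because $|d_j|\le C\rho_j$. By \eqref{slow}, the convolution changes each of the two functions by at most $CL^{-1}\rho_j^{1/2}$. So
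\begin{equation}\label{amp}
|a_j|+|a_j'|\le C\rho_j^{1/2},\qquad|a_ja_j'-d_j|\le CL^{-1}\rho_j.
\end{equation}

Let $(\tau_2,\tau_3,\tau_4,\tau_5)=(1,i,1+i,1-i)$. The numbers $\sigma_s=\sigma(\tau_s)$ are the four fourth roots of unity. Hence $\sigma_s^2=\pm1$, and
\begin{equation}\label{roots}
\frac14\sum_{s=2}^5\sigma_s^2(S-\sigma_s)^2=\mathrm{Id}.
\end{equation}
For $n=6j+s$ with $2\le s\le5$, set $\xi_n=L^n\tau_s$ and
$$U_n=a_j\cos(\xi_n\cdot x),\qquad V_n=\tfrac12\sigma_s^2\,a_j'\cos(\xi_n\cdot x),\qquad r_n=\rho_j.$$
For other $n$, set $U_n=V_n=r_n=0$. Finally, let $U=\sum U_n$ and $V=\sum V_n$.

We have $\rho_j\le C_1\int\sup_{t\in I_j}\Phi_t\le C\log L$. Also, if $t\le\ell(Q)$ then $\Phi_t*\chi_Q(x)\le C\Phi((x-x_Q)/\ell(Q))$, so that $\sum_{t\le\ell(Q)}\fint_Q\Phi_t*|g_t|\le C$. Since $r_n$ only involves scales $t\le L^{11-n}$, it follows that
\begin{equation}\label{carl}
[r_n]\le C\log L.
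\end{equation}
By Lemma \ref{sums}(b), $\|U\|_*+\|V\|_*\le C(\log L)^{1/2}$.

\emph{Step 3: different frequencies.} Let $n'<n$. Cut off the symbol in \eqref{symbol} smoothly to $L^n/4\le|\xi|\le4L^n$ and $L^{n'}/4\le|\eta|\le4L^{n'}$. Because of the factor $\sigma(\xi+\eta)-\sigma(\xi)$, its derivatives $\partial_\xi^\gamma\partial_\eta^{\gamma'}$ are bounded by $C_{\gamma,\gamma'}L^{n'-n}L^{-n|\gamma|}L^{-n'|\gamma'|}$. Its kernel is therefore at most
$$CL^{n'-n}\,L^{2n}(1+L^n|y|)^{-10}\,L^{2n'}(1+L^{n'}|y'|)^{-10}.$$
By \eqref{slow} and \eqref{amp},
$$|N(U_n,V_{n'})|+|N(U_{n'},V_n)|\le CL^{n'-n}(r_n+r_{n'}).$$
Thus $G_n=\sum_{n'<n}\big(N(U_n,V_{n'})+N(U_{n'},V_n)\big)$ satisfies $[G_n]\le CL^{-1}[r_n]$, and has spectrum in $\{|\xi|\le4L^n\}$.

\emph{Step 4: equal frequencies.} Let $n=6j+s$. Suppose that $F$ has spectrum in $\{|\zeta|\le2L^{n-1}\}$, and that $|F|\le r_n^\gamma$ with $\gamma\in\{\frac12,1\}$. If $|\xi|\ge L^n$, then
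\begin{equation}\label{freeze}
S(Fe_\xi)=(\sigma(\xi)F+\tilde F)e_\xi,\qquad|\tilde F|\le CL^{-1}r_n^\gamma,
\end{equation}
where $\tilde F$ has spectrum in the same disc. This follows from \eqref{slow}, since the multiplier $\sigma(\xi+\zeta)-\sigma(\xi)$, cut off to $|\zeta|\le4L^{n-1}$, has kernel at most $CL^{-1}L^{2n-2}(1+L^{n-1}|y|)^{-10}$.

Take $\xi=\pm\xi_n$, and note that $\sigma(\pm\xi)=\sigma(2\xi)=\sigma_s$. Inserting \eqref{freeze} in the definition of $N$, we get
$$N(a_je_\xi,a_j'e_\xi)=E_1,\qquad N(a_je_\xi,a_j'e_{-\xi})=(S-\sigma_s)^2(a_ja_j')+E_2+SE_3,$$
with $|E_1|+|E_2|+|E_3|\le CL^{-1}r_n$. Therefore
$$N(U_n,V_n)=\tfrac14\sigma_s^2(S-\sigma_s)^2(a_ja_j')+F_n+SF_n',$$
where $F_n,F_n'$ have spectrum in $\{|\xi|\le4L^n\}$ and are bounded by $CL^{-1}r_n$.

Summing in $n$ and using \eqref{roots},
$$N(U,V)-\sum_jd_j=\sum_j(a_ja_j'-d_j)+\sum_n(G_n+F_n)+S\sum_nF_n'.$$
By Lemma \ref{sums}(a), \eqref{amp} and \eqref{carl}, the right hand side has $BMO$ seminorm at most $CL^{-1}\log L$. In view of \eqref{bal}, it suffices to take for $L$ a large absolute constant.
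\end{proof}

\section{Products of five Jacobians}\label{prod}

By Gehring's theorem, the $A_\infty$ constants of the Jacobian of a $K$-quasiconformal mapping of $\C$ depend only on $K$. In particular, for every square $Q$,
\begin{equation}\label{gehring}
\|\log J_f\|_*\le C(K),\qquad0\le\log (J_f)_Q-(\log J_f)_Q\le C(K).
\end{equation}
This lets us pass to weak limits, at the price of a bounded error.

\begin{lemma}\label{limit}
Let $f_{j,n}$, $1\le j\le m$, $n\geq1$, be $K$-quasiconformal mappings of $\C$. Let $c_n$ be real constants, and $g_n$ real functions with $\|g_n\|_\infty\le H$. If
$$c_n+g_n+\sum_j\log J_{f_{j,n}}\longrightarrow u$$
as distributions, then there are $K$-quasiconformal mappings $f_j$ such that $\|u-\sum_j\log J_{f_j}\|_\infty\le H+mC(K)$.
\end{lemma}

\begin{proof}
Composing with similarities only changes $c_n$. So we may assume that each $f_{j,n}$ fixes $0$ and maps the unit square onto a set of area $1$. Along a subsequence, $f_{j,n}$ converges locally uniformly to a $K$-quasiconformal mapping $f_j$, and the Jacobians converge weakly in $L^1_{loc}$. By \eqref{gehring} we may also assume that $\log J_{f_{j,n}}\to v_j$ and $g_n\to g$ weakly in $L^2_{loc}$. Then $c_n$ has a limit $c$. Passing to the limit in \eqref{gehring} and shrinking $Q$, we obtain $0\le\log J_{f_j}-v_j\le C(K)$ a.e. Since $u=c+g+\sum v_j$, it only remains to multiply $f_1$ by $e^{c/2}$.
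\end{proof}

Let $\mu$ be periodic with $\|\mu\|_\infty<1$, and let $f$ be a quasiconformal solution of $\bar\partial f=\mu\,\partial f$. For each period $\omega$, the map $f(f^{-1}(\cdot)+\omega)$ is a conformal automorphism of $\C$ without fixed points, hence a translation. So $Df$ is periodic. The mean of $\partial f$ is not zero, since $J_f$ has positive mean. We normalize it to be $1$, and call this solution $f^\mu$. Then $\partial f^\mu=1+S(\mu\,\partial f^\mu)$, that is,
\begin{equation}\label{neumann}
\partial f^\mu=1+S\mu+S(\mu S\mu)+\cdots.
\end{equation}

\begin{lemma}\label{taylor}
Let $\mu$ be smooth and periodic, with $\|\mu\|_\infty\le1/4$. Then $\log|\partial f^\mu|^2\in C(\T^2)$ depends continuously on $\mu$ in the $C^2$ norm, and
\begin{align}
\big\|\log|\partial f^\mu|^2-2\Re S\mu\big\|_*&\le C\|\mu\|_\infty^2,\label{t1}\\
\big\|\log|\partial f^\mu|^2-2\Re S\mu-\Re B(\mu,\mu)\big\|_*&\le C\|\mu\|_\infty^3.\label{t2}
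\end{align}
\end{lemma}

\begin{proof}
By Leibniz's rule, the term of order $n\geq2$ in \eqref{neumann} has $W^{2,2}(\T^2)$ norm at most $Cn^2\|\mu\|_{C^2}^2\|\mu\|_\infty^{n-2}$. So the series converges uniformly. A quasiconformal mapping with smooth coefficient is a diffeomorphism, so $\partial f^\mu$ has no zeros, and the continuity follows. For the same reasons, if $|\lambda|\|\mu\|_\infty<1$ then
$$\log|\partial f^{\lambda\mu}|^2=\Re\sum_{n\ge1}\lambda^nu_n,\qquad u_1=2S\mu,\quad u_2=B(\mu,\mu).$$
On the circle $|\lambda|\|\mu\|_\infty=1/2$, the left hand side has $BMO$ seminorm at most $C$, by \eqref{gehring}. Taking Fourier coefficients on this circle, we get $\|u_n\|_*\le C(2\|\mu\|_\infty)^n$. Both estimates follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
Let $t,k>0$ be small. Given $b\in X_P$, take $U,V$ from Proposition \ref{onto}. Put $\alpha=t(U-V)$, $\beta=t(U+V)$, and
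$$\mu_j=k\cos\Big(\alpha+\frac{2\pi j}5\Big)+ik\cos\Big(\beta+\frac{4\pi j}5\Big),\qquad j=1,\dots,5.$$
Then $\|\mu_j\|_\infty\le2k$. Expanding the cosines and summing over the fifth roots of unity, we find that $\sum\mu_j=0$ and
$$\sum_jB(\mu_j,\mu_j)=\frac{5k^2}2\Big(B(e^{i\alpha},e^{-i\alpha})-B(e^{i\beta},e^{-i\beta})\Big).$$
Let $W(b)=\sum_j\log|\partial f^{\mu_j}|^2$, which depends continuously on $b$, and let $\lambda=10k^2t^2$. Since $N(\beta,\beta)-N(\alpha,\alpha)=4t^2N(U,V)$, Lemma \ref{conj} and \eqref{t2} give
$$\|W(b)-\lambda\Re N(U,V)\|_*\le C(k^2t^4+k^3).$$
Consequently,
$$\|\Pi_P(b-W(b)/\lambda)\|_*\le\tfrac14+C(t^2+kt^{-2}).$$
We fix first $t$ and then $k_0$, both absolute, so that the right hand side is at most $1/2$ for all $k\le k_0$.

Assume now that $u$ is periodic and $\|u\|_*\le\epsilon$. Choose $k=C\sqrt\epsilon$ so that $\lambda=2\|\psi\|_1\epsilon$. If $\epsilon_0$ is small, then $k\le k_0$. The continuous map
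$$b\longmapsto\Pi_P\Big(b+\frac{u-W(b)}\lambda\Big)$$
sends $X_P$ into itself. By Brouwer's theorem it has a fixed point $b_P$. It follows that $W(b_P)$ and $u$ have the same Fourier coefficients for $0<|\xi|\le P/2$. The functions $W(b_P)$ are bounded in $BMO$. Hence, after adding constants, they converge weakly to $u$ as $P\to\infty$. Since $\log J_{f^\mu}=\log|\partial f^\mu|^2+\log(1-|\mu|^2)$, Lemma \ref{limit} proves the theorem for periodic $u$. By scaling, the size of the period is irrelevant.

For a general $u$, restrict it to $[-n,n]^2$ and extend by even reflections. This gives periodic functions, with $BMO$ seminorm at most $C\epsilon$, that converge to $u$. We apply the periodic case to each of them, and use Lemma \ref{limit} once more.
\end{proof}

\section{Geometric means}\label{geom}

In this section all functions are real. Let $\A=\{\log w:w\in A_\infty\}$ and $\A_1=\{\log w:w\in A_1\}$. Let $\PP$ be the class $BLO$, that is, the set of locally integrable $v$ such that $v\ge v_Q-C$ a.e.\ on $Q$, with $C$ independent of $Q$. It is a convex cone, and $L^\infty\subset\PP\subset BMO$. We write $u\preceq v$ if $v-u\in\PP$. The following facts will be used.

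\begin{enumerate}
\item[(i)] (Coifman and Rochberg \cite{CR}.) $\PP=\bigcup_{t>0}t\A_1$. If $0<Mh<\infty$ a.e.\ and $0<\delta<1$, then $[(Mh)^\delta]_{A_1}\le C(\delta)$. In particular $\|\log Mh\|_*\le C_2$, an absolute constant. Taking $h=e^v$, every $v\in\A_1$ differs by a bounded function from one with seminorm at most $C_2$.
\item[(ii)] (Jones \cite{Jo}.) $w\in A_p$ if and only if $w=w_1w_2^{1-p}$ with $w_1,w_2\in A_1$, quantitatively. Hence $\A=\A_1-\PP$ and $BMO=\PP-\PP$.
\item[(iii)] If $0\preceq v'\preceq v$ and $v\in\A_1$, then $v'\in\A_1$.
\item[(iv)] (Reimann \cite{Re}, Uchiyama \cite{U1}.) If $f$ is quasiconformal, then $u\mapsto u\circ f$ is an isomorphism of $BMO$ that maps $\PP$ onto $\PP$, and $u\mapsto u\circ f+\log J_f$ maps $\A$ onto $\A$.
\end{enumerate}

For (iii), let $v''=v-v'$. Then $\fint_Qe^{v'}\le Ce^{-v''_Q}\fint_Qe^v\le Ce^{v'_Q}\le Ce^{v'}$ a.e.\ on $Q$. For (iv), recall that $f(Q)$ contains a square, and is contained in a concentric square $Q'$ of comparable size. The reverse H\"older inequality for $J_{f^{-1}}$ gives $\fint_Q|u\circ f-u_{Q'}|\le C\|u\|_*$, which proves the claims about $BMO$ and $\PP$. If $w\in A_\infty$ and $E\subset Q$, then $w(f(E))/w(f(Q))\le C(|E|/|Q|)^\delta$ for some $\delta>0$, which says that $(w\circ f)J_f\in A_\infty$. The same applies to $f^{-1}$.

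We first show that $\PP$ has the Riesz decomposition property.

\begin{lemma}\label{riesz}
If $v_1,v_2\in\PP$ and $0\preceq v\preceq v_1+v_2$, then there is a function $c$ such that $0\preceq c\preceq v_1$ and $0\preceq v-c\preceq v_2$.
\end{lemma}

\begin{proof}
Let $a_1=0$, $a_2=v-v_2$, $b_1=v$ and $b_2=v_1$. Then $a_i\preceq b_j$ for all $i,j$, and we must find $c$ with $a_i\preceq c\preceq b_j$ for all $i,j$.

Fix $0\le\phi\in C_c^\infty(\D)$ with integral $1$, and write $u(x,t)=\phi_t*u(x)$. For $u\in BMO$,
\begin{equation}\label{ext}
\begin{gathered}
t|\nabla_xu(x,t)|+t^2|\nabla_x\partial_tu(x,t)|\le C\|u\|_*,\\
\fint_Q|u(x,t)-u(x,\ell(Q))|\,dx\le C\|u\|_*\quad\text{if }t\le\ell(Q).
\end{gathered}
\end{equation}
Since $b_j-a_i\in\PP$, there is $H>0$ such that
\begin{equation}\label{incr}
a_i(x,t)-a_i(x,s)-H\le b_j(x,t)-b_j(x,s),\qquad t\le s.
\end{equation}
For $T>1$ and $t\le T$, define
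$$c_T(x,t)=\sup\sum_{r=1}^n\big(a_{i_r}(x,t_r)-a_{i_r}(x,t_{r-1})-H\big).$$
The supremum is over all $n\ge1$, all chains $T=t_0\ge\dots\ge t_n=t$, and all $i_r\in\{1,2\}$. It is finite by \eqref{incr}. By \eqref{ext}, each sum has $x$-gradient at most $C\int_t^Ts^{-2}ds$, so $c_T(\cdot,t)$ is Lipschitz with constant $C/t$. Moreover, for $t\le s\le T$,
$$a_i(x,t)-a_i(x,s)-H\le c_T(x,t)-c_T(x,s)\le b_j(x,t)-b_j(x,s)+H.$$
For the first inequality, add one link to a chain ending at $s$. For the second, insert $s$ in a chain ending at $t$, which costs $H$, and apply \eqref{incr} to each of the links below $s$.

Let $h(x,t)$ be any of the four functions $c_T-a_i$, $b_j-c_T$. We have shown that
$$-H\le h(x,t)-h(x,s)\le u(x,t)-u(x,s)+H$$
for some $u$ of the form $b_j-a_i$. Take $t=1/T$, and $s=\ell(Q)\in[1/T,T]$. By \eqref{ext} and the Lipschitz bound at height $s$,
$$\fint_Qh(x,1/T)\,dx-C\le h(x_Q,s)\le\inf_Qh(\cdot,1/T)+C.$$
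Thus $h(\cdot,1/T)$ satisfies the inequality defining $\PP$ on these squares, with a constant independent of $T$. On smaller squares the same is true by the Lipschitz bound. In particular, after subtracting constants, the functions $c_T(\cdot,1/T)$ are bounded in $L^2_{loc}$. Let $c$ be a weak limit along a sequence $T\to\infty$. The inequality defining $\PP$ is preserved by weak limits, so $c-a_i$ and $b_j-c$ belong to $\PP$.
\end{proof}

For a linear functional $\Lambda$ on $BMO$ and a quasiconformal mapping $f$, let $\Lambda_f(u)=\Lambda(u\circ f)$. Define
$$E(\Lambda)=\sup_{u\in\A}\Lambda(u),\qquad G(\Lambda)=\sup_{g\text{ quasiconformal}}\Lambda(\log J_g).$$
By (iv) and the chain rule,
\begin{equation}\label{cocycle}
E(\Lambda_f)=E(\Lambda)-\Lambda(\log J_f),\qquad G(\Lambda_f)=G(\Lambda)-\Lambda(\log J_f).
\end{equation}
Also, by (ii),
\begin{equation}\label{pos}
E(\Lambda)=\sup_{v\in\A_1}\Lambda(v)\qquad\text{if }\Lambda\ge0\text{ on }\PP.
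\end{equation}
Let $\mathcal L$ be the set of bounded linear functionals on $BMO$ that vanish on $L^\infty$ and satisfy $G(\Lambda)<\infty$. It is invariant under $\Lambda\mapsto\Lambda_f$. Put $\epsilon_1=\epsilon_0/5$. By Theorem \ref{five}, every $u$ with $\|u\|_*\le\epsilon_1$ equals $\frac15\sum_{j=1}^5\log J_{f_j}$ modulo $L^\infty$. Therefore
\begin{equation}\label{lower}
G(\Lambda)\ge\epsilon_1\|\Lambda\|,\qquad\Lambda\in\mathcal L.
\end{equation}

\begin{lemma}\label{dual}
If $\Lambda\in\mathcal L$, then $E(\Lambda)=G(\Lambda)$.
\end{lemma}

\begin{proof}
The main point is that $\Lambda\ge0$ on $\PP$. Let
$$n(\Lambda)=\sup_{v\in\A_1}(-\Lambda(v)),$$
so that $0\le n(\Lambda)\le C_2\|\Lambda\|$ by (i). We want to prove that $n(\Lambda)=0$. For $v\in\PP$, define the negative part of $\Lambda$ by the Riesz--Kantorovich formula
$$\Lambda^-(v)=\sup\{-\Lambda(v'):0\preceq v'\preceq v\}.$$
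It is finite by (i) and (iii). It is clearly nonnegative, positively homogeneous and superadditive, and it is subadditive by Lemma \ref{riesz}. So it extends to a linear functional on $\PP-\PP=BMO$. This functional vanishes on $L^\infty$, because $\pm L^\infty\subset\PP$. By (iii) and \eqref{pos}, $n(\Lambda)=E(\Lambda^-)$. By (iv), $(\Lambda_f)^-=(\Lambda^-)_f$. Hence \eqref{cocycle} gives
\begin{equation}\label{ncocycle}
n(\Lambda_f)=n(\Lambda)-\Lambda^-(\log J_f).
\end{equation}

Suppose that $n$ does not vanish identically on $\mathcal L$. Then there is a largest $\kappa\in[0,\infty)$ such that $G\ge\kappa n$ on $\mathcal L$. Let $\theta=\epsilon_1/C_2$, $\Lambda\in\mathcal L$ and $v\in\A_1$. By (i) and Theorem \ref{five}, $-\theta v=\frac15\sum\log J_{f_j}$ modulo $L^\infty$. Using \eqref{cocycle} and \eqref{ncocycle},
\begin{align*}
G(\Lambda)&=\frac15\sum_jG(\Lambda_{f_j})-\theta\Lambda(v)\ge\frac\kappa5\sum_jn(\Lambda_{f_j})-\theta\Lambda(v)\\
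&=\kappa\big(n(\Lambda)+\theta\Lambda^-(v)\big)-\theta\Lambda(v)\ge\kappa\,n(\Lambda)-\theta\Lambda(v).
\end{align*}
Taking the supremum in $v$, we get $G\ge(\kappa+\theta)n$ on $\mathcal L$, a contradiction.

So every element of $\mathcal L$ is nonnegative on $\PP$. By \eqref{pos}, (i) and \eqref{lower}, it follows that $E\le\theta^{-1}G$ on $\mathcal L$. Then, for every quasiconformal $f$,
$$0\le E(\Lambda)-G(\Lambda)=E(\Lambda_f)-G(\Lambda_f)\le\theta^{-1}\big(G(\Lambda)-\Lambda(\log J_f)\big).$$
The infimum of the right hand side over $f$ is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\A$ is convex, by H\"older's inequality. So \eqref{mean} implies $w\in A_\infty$, by Gehring's theorem.

For the converse, let $\mathcal C$ be the sum of $L^\infty$ and the convex hull of the functions $\log J_f$. It is convex, and contains the ball $\|u\|_*\le\epsilon_1$. Suppose that some $u\in\A$ is not in $\mathcal C$. Since $\mathcal C$ has nonempty interior, there is a bounded functional $\Lambda\ne0$ on $BMO$ with $\Lambda\le\Lambda(u)$ on $\mathcal C$. Then $\Lambda\in\mathcal L$, and $0<G(\Lambda)\le\Lambda(u)$ by \eqref{lower}. By the reverse H\"older inequality, $(1+\delta)u\in\A$ for some $\delta>0$. Lemma \ref{dual} now gives $(1+\delta)\Lambda(u)\le G(\Lambda)\le\Lambda(u)$, which is impossible. Hence $\A\subset\mathcal C$.

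Let $u=\log w\in\A$. Applying this to $(1+\delta)u$, we can write $u=\sum t_j\log J_{f_j}$ modulo $L^\infty$, with finitely many $t_j>0$ and $\sum t_j<1$. Choose positive rationals $q_j$ so close to $t_j$ that $q_0=1-\sum q_j>0$ and $\|\sum(t_j-q_j)\log J_{f_j}\|_*\le q_0\epsilon_1$. Modulo $L^\infty$, this last sum is $q_0/5$ times a sum of five logarithms of Jacobians. So $u$ is, modulo $L^\infty$, a convex combination with rational coefficients. Repeating the mappings as needed, we get \eqref{mean}.

It remains to prove the uniformity. Fix $p$ and a bound for $[w]_{A_p}$. We claim that \eqref{mean} can be achieved on the unit square $Q_0$, with $K$-quasiconformal mappings and with $(m,K,C)$ independent of $w$. Otherwise, for each $n$ there is a weight $w_n$ in our class for which $(n!,n,n)$ fails. Translate $w_n$ so that the square in question is $Q_n=Q_0+2n$. Write $w_n=w_{n,1}w_{n,2}^{1-p}$ as in (ii). Constant factors are irrelevant, so we may assume that $\int_{Q_n}w_{n,i}=1$. For some $s>1$, the weights $w_{n,i}^s$ are uniformly in $A_1$. Let $h_i=\sum_nw_{n,i}^s\chi_{Q_n}$. On $Q_n$ we have
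$$w_{n,i}^s\le Mh_i\le M(w_{n,i}^s)+C\le Cw_{n,i}^s.$$
Thus the single weight $(Mh_1)^{1/s}(Mh_2)^{(1-p)/s}$, which is in $A_p$ by (i) and (ii), is uniformly comparable to $w_n$ on $Q_n$. Its representation \eqref{mean} contradicts the choice of $w_n$ for large $n$. This proves the claim. By scaling, the claim holds on every square with the same constants. Lemma \ref{limit}, applied to $m\log w$ along an exhaustion of $\C$ by squares, finishes the proof.
\end{proof}

\section{Applications}\label{app}

Bonk, Heinonen and Saksman asked whether a quasiconformal Jacobian can blow up on any prescribed null set. This is possible for sets of dimension less than one \cite{KM}, but not in general \cite{Ko}. Nor can a Jacobian tend to zero on a segment. For products, there is no restriction of either kind.

\begin{coro}
Let $E\subset\C$ have measure zero, and let $K>1$. There are $K$-quasiconformal mappings $f_1,\dots,f_5$ such that
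$$\operatorname*{ess\,lim}_{y\to x}\,J_{f_1}(y)\cdots J_{f_5}(y)=\infty\qquad\text{for every }x\in E.$$
The same holds with $0$ in place of $\infty$.
\end{coro}

\begin{proof}
Take nonempty open sets $O_n\supset E$ with $|O_n|\le2^{-n}$, and let $h=\sum\chi_{O_n}$. Then $h\in L^1$, and $Mh\ge n$ on the open set $O_1\cap\dots\cap O_n$. By (i), Theorem \ref{five} applies to $u=\pm\delta\log Mh$ for small $\delta>0$.
\end{proof}

Lemma \ref{taylor} also shows that the distortion in Theorem \ref{five} has the right order, for any fixed number of factors. In this sense the use of the second order term is unavoidable.

\begin{prop}\label{sharp}
Let $f_1,\dots,f_m$ be quasiconformal, with Beltrami coefficients bounded by $k\le1/4$. If $J_{f_1}\cdots J_{f_m}$ is comparable to $|x_2|^\epsilon$, then $|\epsilon|\le Cmk^2$, with $C$ absolute.
\end{prop}

\begin{proof}
Let $\mu_j$ be the periodic function that agrees with the coefficient of $f_j$ on $(-\pi,\pi)^2$. On this square $f_j$ and $f^{\mu_j}$ differ by a conformal map, so $\log J_{f_j}-\log|\partial f^{\mu_j}|^2$ is bounded on $[-1,1]^2$. Estimate \eqref{t1} holds for $\mu_j$, by mollification, the $L^2$ convergence of \eqref{neumann}, and Fatou's lemma.

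Take $0\le\phi\in C_c^\infty(-1,1)$ with integral $1$. For $0<\delta<1/2$, let
$$h(x)=\phi(x_1)\big(\delta^{-1}\phi(x_2/\delta)-\phi(x_2)\big),$$
regarded as a function on $\T^2$. We have $\bar\partial(Sh+h)=\partial h/\partial x_1$, and the periodic Cauchy kernel is integrable. So $\|Sh\|_1\le C$, and $\int h\,S\mu_j=\int\mu_j\,Sh$ stays bounded as $\delta\to0$. Comparing averages over squares of sides $\delta$ and $2$ gives $|\int hv|\le C\|v\|_*\log(1/\delta)$ for $v\in BMO$. Finally, $\int h\log|x_2|=\log\delta$. Altogether,
$$|\epsilon|\log(1/\delta)\le Cmk^2\log(1/\delta)+O(1),$$
and we let $\delta\to0$.
\end{proof}

The weight $|x_2|^\epsilon$ shows that one mapping is not enough in Theorem \ref{five}, but we do not claim that five are needed. The proof is also tied to the plane, where the Beltrami coefficient can be prescribed freely.

\begin{quest}
Do two mappings suffice in Theorem \ref{five}? Can $m$ be taken to be an absolute constant in Theorem \ref{main}? Do these theorems have counterparts in $\mathbb R^n$, $n\ge3$?
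\end{quest}

\end{document}
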